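# A McKean–Vlasov SDE from the 2D vertex-reinforced jump process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $H^{2|2}$ supersymmetric sigma model on $\mathbf Z^2$ at large inverse temperature $W$, together with the vertex-reinforced jump process and the edge-reinforced random walk. In a box of side $e^{qW}$, the field at the centre converges as $W\to\infty$. For $q<2\pi$ the limit is log-normal and solves an SDE whose coefficient depends on the law of the solution. For $q\ge2\pi$ the limit is zero. The model therefore leaves its weak-disorder regime at the length $e^{(2\pi+o(1))W}$ predicted by one-loop renormalization. We also obtain the multipoint statistics and an Erdős–Taylor theorem for both walks.

## 1 Introduction

Let $W$ be a large parameter. Give the edges of $\mathbf Z^2$ weights $W_e$ that are either all equal to $W$ or independent $\mathrm{Gamma}(W,1)$ variables. Given the weights, let $\beta$ be the field of Sabot, Tarrès and Zeng [STZ17, SZ19], determined by
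$$\mathbf E\, e^{-\sum_x\lambda_x\beta_x}=\exp\Big\{-\sum_{xy}W_{xy}\Big(\sqrt{(1+\lambda_x)(1+\lambda_y)}-1\Big)\Big\}\prod_x(1+\lambda_x)^{-1/2}$$
for finitely supported $\lambda\ge0$. Consider the random Schrödinger operator
$$Hf(x)=2\beta_xf(x)-\sum_{y\sim x}W_{xy}f(y).$$
Its restriction $H_U$ to a finite set $U$ is positive definite. Our object of study is the positive function $\psi_U$ that solves
$$H\psi_U=0\ \text{ in }U,\qquad \psi_U=1\ \text{ outside }U.\tag{1.1}$$
We write $\psi_L$ when $U=[-L,L]^2$.

For constant weights, $\log\psi_U$ is the horospherical field of Zirnbauer's $H^{2|2}$ model [Zir91, DSZ10], a model of Anderson localization, with wired boundary conditions. The same function governs two walks. The *vertex-reinforced jump process* (VRJP) jumps to a neighbour $y$ at rate $W(1+\text{time spent at }y)$. The *edge-reinforced random walk* (ERRW) chooses an incident edge with probability proportional to $W$ plus the number of its previous crossings. Start either walk at $0$ and stop it on leaving $U$. Its sequence of steps is then a mixture of random walks with conductances $W_{xy}\psi_U(x)\psi_U(y)$, with the environment drawn from $\psi_U(0)\,\mathrm d\mathbf P$ [ST15, STZ17]. Constant weights give the VRJP, and Gamma weights give the ERRW.

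For small $W$ these models are localized in every dimension [DS10, ST15, ACK14]. For large $W$ they are delocalized in dimension three and higher [DSZ10, DST15], and the transition is unique [Pou24]. In dimension two, localization is expected for every $W$, but only beyond a length exponentially large in $W$. The one-loop calculation of Polyakov [Pol75], continued to this target, predicts the exponent $2\pi W$.

The two-dimensional results that we know are of Mermin–Wagner type. They give recurrence [MR09, SZ19, BHS19] and power-law decay of fractional moments of the environment [Sab21, KP21]. They bound the length from above and do not identify the exponent. We are not aware of an earlier proof that $\psi_L(0)$ stays nondegenerate up to any length $e^{cW}$. For a compact target, exact mass asymptotics for the $O(4)$ model were recently obtained in [OAI26], which we do not use.

We determine the length, and the law of the field below it. The limit is the solution of
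$$\mathrm dZ(q)=\frac{e^{-\bar u(q)}}{\sqrt{2\pi}}\,Z(q)\,\mathrm dB(q),\qquad Z(0)=1,\qquad \bar u(q)=\mathbf E\log Z(q),\tag{1.2}$$
where $B$ is a Brownian motion and the continuous function $\bar u$ is part of the unknown. Put $\tau(q)=\frac1{2\pi}\int_0^qe^{-2\bar u}$. Then $\log Z(q)\sim N(-\tau(q)/2,\tau(q))$, so $\tau'=e^\tau/2\pi$. Hence (1.2) has a solution exactly on $[0,2\pi)$, it is unique in law, and
$$\tau(q)=\log\frac{2\pi}{2\pi-q}.$$

In the following theorems, either choice of weights is allowed, $W\to\infty$, and $L=L(W)\ge2$ satisfies $W^{-1}\log L\to q$.

**Theorem 1.1.** *If $q<2\pi$, then $\psi_L(0)\to Z(q)$ in law. If $q\ge2\pi$, then $\psi_L(0)\to0$ in probability.*

For the walks we obtain a counterpart of the Erdős–Taylor theorem [ET60].

**Theorem 1.2.** *Let $V_L$ be the number of visits to the origin by the VRJP or the ERRW, started there, before it leaves $[-L,L]^2$. If $q<2\pi$, then*
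$$\frac{V_L}{4W}\xrightarrow{\ \mathrm{law}\ }\mathbf e\int_0^{\tau(q)}e^{2B(t)+t}\,\mathrm dt,$$
*where $\mathbf e$ is a standard exponential variable independent of $B$. If $q\ge2\pi$, then $V_L/W\to\infty$ in probability.*

Values at several points have an ultrametric covariance.

**Theorem 1.3.** *Let $q<2\pi$. Let $x_1,\dots,x_n\in[-L/2,L/2]^2$ depend on $W$, and suppose that $W^{-1}\log(2+|x_i-x_k|)\to q_{ik}$. Then $(\log\psi_L(x_i))_{i\le n}$ converges in law to a Gaussian vector with means $-\tau(q)/2$ and covariances $\tau(q)-\tau(q_{ik})$.*

These results locate the scale at which the field degenerates. They do not prove exponential decay beyond that scale.

### 1.1 The exponential scale

To first order, $\log\psi_L$ is a Gaussian free field divided by $\sqrt W$. Each doubling of $L$ adds variance $\log2/(2\pi W)$, so the natural time variable is $q=W^{-1}\log L$.

Over a range of $q$ of order one, the fine scales change the stiffness seen by the coarse ones. A planar medium with weakly fluctuating conductances conducts like their geometric mean [Mat67, Dyk71]. At scale $r=e^{qW}$ the stiffness should therefore be
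$$We^{2\bar u(q)}=W-\frac{\log r}{2\pi}.$$
This explains (1.2). The resulting law has the same form as for the subcritical two-dimensional directed polymer [CSZ17].

### 1.2 Sketch of the proof

We follow the scheme that Dunlap and Gu [DG22] introduced for the nonlinear stochastic heat equation. A short stretch of scales contributes negligibly to the field. Across such a stretch, everything coarser can be replaced by a random constant. What remains is a scalar martingale whose diffusivity is a functional of its own law. Sections 3–5 carry this out for (1.1). Section 5 proves the geometric-mean rule by homogenizing on finitely many windows of scales. For quantitative homogenization in log-correlated media, see [ABK26].

In [DG22] the a priori bounds come from the Itô isometry, which has no analogue here. We use an induction on scales in which fluctuations are bounded through resistances, as in [DSZ10]. Section 2 gives the basic inequality. Sections 3–5 assume a bound, with an arbitrary constant $K$, up to some scale, and identify the limit up to that scale. That limit does not depend on $K$. In Section 6 this lets us recover the bound at the next scale with a constant independent of $K$, which closes the induction for every $q<2\pi$.

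**Notation.** A *square* is a square set of lattice sites. A *block* is a square, in any position, whose side is a power of two. The square concentric with $b$ and three times as large is $3b$. We write $\langle f\rangle_S$ for the average over $S$ and $(f,f')$ for the $\ell^2$ product. We set
$$\Lambda_j(x)=x+[-2^j,2^j]^2,\quad \Lambda_j=\Lambda_j(0),\quad q_j=\frac{j\log2}W,\quad g=\lceil\log_2W\rceil,\quad\Gamma=2^g.$$

There is an absolute constant $C_0$ such that $W_e/W\in[1/C_0,C_0]$ with probability at least $1-e^{-100W}$. Call such an edge *tame*. Deterministic estimates below assume that the edges involved are tame.

## 2 Increments of block averages

We use the following facts from [STZ17, SZ19]; see also [LW20]. The law of the environment is invariant under the symmetries of the lattice. The environment in $U$, meaning $\beta_U$ and the weights of edges touching $U$, is independent of that in any set at graph distance at least two from $U$. The variable $\psi_U(x)$ is a mean-one martingale in $U$. Finally, let $G_U=H_U^{-1}$, extended by zero. Given the weights, $\beta_U$ has density
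$$\nu_U^\eta=\mathbf 1_{H_U>0}\Big(\frac2\pi\Big)^{|U|/2}\frac{\exp\{-\frac12(1,H_U1)-\frac12(\eta,G_U\eta)+(\eta,1)\}}{\sqrt{\det H_U}},\tag{2.1}$$
with $\eta=\eta_U$ given by $\eta_U(x)=\sum_{y\notin U}W_{xy}$. Note that $\psi_U=G_U\eta_U$ on $U$.

For $\theta\ge0$, the martingale in the next lemma is due to Disertori, Merkl and Rolles [DMR17]. We need signed $\theta$ as well.

**Lemma 2.1.** *For finitely supported real $\theta$, the variable*
$$Y_U(\theta)=\exp\{(\theta,1-\psi_U)-\tfrac12(\theta,G_U\theta)\}$$
*is a supermartingale in $U$, and a martingale if $\theta\ge0$. Moreover $\mathbf P(G_U(x,x)>s)\le s^{-1/2}$.*

*Proof.* Condition on the weights. Let $U'=U\cup\{z\}$ and $w=(W_{xz})_{x\in U}$. Change variables from $\beta_z$ to $y=1/G_{U'}(z,z)=2\beta_z-(w,G_Uw)$. For any real $\eta$, the Schur complement formula gives
$$\nu^\eta_{U'}\,\mathrm d\beta_z=\nu_U^{\eta+w}\,\frac{e^{-(y-a)^2/2y}}{\sqrt{2\pi y}}\,\mathrm dy,\qquad a=\eta_z+(w,G_U\eta).$$
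The integral over $y>0$ is $e^{a-|a|}\le1$, with equality if $\eta\ge0$. Since $\nu_U^{\eta_U+\theta}=\nu_U^{\eta_U}Y_U(\theta)$ and $\eta_{U'}+w=\eta_U$ on $U$, the first claim follows. The second holds because the conditional density of $y$ is at most $(2\pi y)^{-1/2}$. ∎

Fix $U$ and write $\psi=\psi_U$. Put $c_{xy}=W_{xy}\psi(x)\psi(y)$ and $\mathcal E_S(F)=\sum_{e\subset S}c_e(\nabla_eF)^2$, with $\mathcal E=\mathcal E_{\mathbf Z^2}$. If $F$ vanishes outside $U$, then $(\psi F,H\psi F)=\mathcal E(F)$. So for $V\subset U$,
$$G_V(x,y)=\psi(x)\psi(y)\gamma_V(x,y),\tag{2.2}$$
where $\gamma_V$ is the Green function of the conductances $c$ in $V$. Likewise, $Hf=0$ at a site of $U$ exactly when $f/\psi$ is $c$-harmonic there.

Let $R$ be a square, or a rectangle of aspect ratio two. The Sobolev inequality $W^{1,1}\subset L^2$ and Cauchy–Schwarz give
$$\big\langle(F-\langle F\rangle_R)^2\big\rangle_R\le CW^{-1}\langle\psi^{-2}\rangle_R\,\mathcal E_R(F).\tag{2.3}$$

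We measure the size and the roughness of $\psi$ by
$$m_U(S)=\langle\psi_U\rangle_S,\qquad N_U(S)=\langle\psi_U^8\rangle_S\langle\psi_U^{-8}\rangle_S,$$
and drop $U$ when it is clear. If $S'\subset S$ and $r=|S|/|S'|$, then Jensen's inequality gives
$$\langle(\psi/m(S))^{\pm8}\rangle_S\le N(S),\qquad N(S')\le r^2N(S),\qquad\Big(\frac{m(S')}{m(S)}\Big)^{\pm1}\le rN(S)^{1/8}.\tag{2.4}$$
Suppose that $N\le K$ on a block $B$ and on all blocks of its dyadic subdivisions. Then $\psi^{\pm8}$ are dyadic $A_2$ weights, and the reverse Hölder inequality [CF74] gives
$$\sum_S\psi^{\pm8}\le C_K\Big(\frac{|S|}{|B|}\Big)^{c_K}\sum_B\psi^{\pm8}\qquad\text{for all }S\subset B,\tag{2.5}$$
with $c_K>0$.

The following planar Harnack inequality is of a known type; compare [BS21].

**Lemma 2.2.** *Let $b$ be a square. If $h>0$ is $c$-harmonic in $3b$, then $\operatorname{osc}_b\log h\le CN(3b)^{1/8}$.*

*Proof.* Let $b$ have side $\rho\ge2$. Choose $\chi$ equal to $1$ within distance $\rho/2$ of $b$ and to $0$ at distance $\rho$ or more, with $|\nabla\chi|\le2/\rho$. Testing the equation with $\chi^2/h$ gives
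$$\sum_{xy} c_{xy}\big(\chi_x\sqrt{h_y/h_x}-\chi_y\sqrt{h_x/h_y}\big)^2=\sum_e c_e(\nabla_e\chi)^2\le CW\langle\psi^2\rangle_{3b}.$$
Where $\chi=1$, the square on the left is at least $(\nabla\log h)^2$. By Cauchy–Schwarz, the sum of $|\nabla\log h|$ over those edges is at most $C\rho N(3b)^{1/8}$. They contain $\rho/2$ disjoint square circuits enclosing $b$. On one of these the oscillation of $\log h$ is at most $CN(3b)^{1/8}$, and the maximum principle finishes the proof. ∎

Let $\mathcal B_k$ be the partition of a block $B$ into $4^k$ equal blocks. For $b,b'\in\mathcal B_k$ sharing a side, write $b\sim b'$ and $\delta_{bb'}=|\log(m(b)/m(b'))|$.

**Proposition 2.3.** *Let $U$ be a square and $B$ a block of side $2^j\le e^{7W}$. Let $1\le k\le\min(j,10g)$ and $1\le t\le W^2$. Outside an event of probability $3e^{-t}$, if $k=1$ or $N(B)\le W$, then*
$$\sum_{b\sim b'}\frac{\delta_{bb'}^2}{N(b\cup b')^{1/2}}\le C\,\frac{4^k\log W+t}{W}.\tag{2.6}$$
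*The constant is absolute. If $k=j$, the denominators on the left may be omitted.*

*Proof.* We use the method of mixtures for self-normalized processes [PKL04, APS11]. Put $n=4^k$, $\lambda=W^{100}$, and
$$\theta_b=\mathbf 1_b/|b|,\qquad y_b=1-m(b),\qquad \Sigma_{bb'}=(\theta_b,G_U\theta_{b'}).$$
Average the inequality $\mathbf EY_U(\sum\xi_b\theta_b)\le1$ over $\xi\sim N(0,\lambda I)$ and apply Markov's inequality. Outside an event of probability $e^{-t}$,
$$T:=y\cdot(\Sigma+\lambda^{-1})^{-1}y\le2t+\log\det(I+\lambda\Sigma).$$

*Step 1: the determinant.* Let $\mu_1\ge\mu_2\ge\cdots$ be the eigenvalues of $\Sigma$. Truncate $G_U(x,x)^{1/2}$ at $|B|e^t$. By Lemma 2.1, outside an event of probability $2e^{-t}$,
$$\langle G_U(x,x)^{1/2}\rangle_B\le(1+\log|B|+t)e^t.$$
Since $\mu_1\le\operatorname{tr}\Sigma\le n^3\langle G_U(x,x)^{1/2}\rangle_B^2$, we get $\log(1+\lambda\mu_1)\le2t+C\log W$.

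Now let $|\xi|=1$ and $\sum\xi_bm(b)=0$, and put $\theta=\sum\xi_b\theta_b$. Then $\theta\psi$ has sum zero. By (2.2) and (2.3),
$$\xi\cdot\Sigma\xi=\sup_F\frac{(\theta\psi,F)^2}{\mathcal E(F)}\le Cn^2N(B)^{1/4}/W,$$
where $F$ vanishes outside $U$. This bounds $\mu_2$. If $k=1$ we simply bound all four eigenvalues by $\mu_1$. In either case $T\le C(n\log W+t)$.

*Step 2: a test function.* Let $\zeta=(\Sigma+\lambda^{-1})^{-1}y$ and $F=1+\psi^{-1}G_U\sum\zeta_b\theta_b$. Then $\mathcal E(F)=\zeta\cdot\Sigma\zeta$ and $\langle\psi F\rangle_b=1+\epsilon_b$, where $\epsilon_b=-\zeta_b/\lambda$. Thus
$$\mathcal E(F)+\lambda\sum_b\epsilon_b^2=T.$$
The $\psi$-weighted average of $F$ on $b$ is $(1+\epsilon_b)/m(b)$. Compare the two weighted averages in $R=b\cup b'$ with $\langle F\rangle_R$, using Cauchy–Schwarz and (2.3). This gives
$$\tanh(\delta_{bb'}/2)\le CN(R)^{1/8}(\mathcal E_R(F)/W)^{1/2}+|\epsilon_b|+|\epsilon_{b'}|.$$
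By (2.4), $\delta_{bb'}\le CN(R)^{1/8}\tanh(\delta_{bb'}/2)$. Squaring and summing proves (2.6).

If $k=j$, the blocks are sites. Then $|\epsilon_x|\le1/2$ and
$$\mathcal E_{\{x,y\}}(F)=W_{xy}\Big((1+\epsilon_x)\sqrt{\psi(y)/\psi(x)}-(1+\epsilon_y)\sqrt{\psi(x)/\psi(y)}\Big)^2,$$
so $\delta_{xy}^2\le C(\mathcal E_{\{x,y\}}(F)/W+\epsilon_x^2+\epsilon_y^2)$. ∎

## 3 Replacing the coarse scales by a constant

Fix $Q<2\pi$ and $K\ge2$. Call a block *bad* for $U$ if $N_U>K$ on it, and *minimal* if it contains no smaller bad block. Our induction hypothesis is the following.

> $\mathrm H(J)$: for every square $U$ and every block $B$ of side at most $2^J$, the probability that $B$ is a minimal bad block for $U$ is at most $e^{-40W}$.

Throughout Sections 3–5, $W\to\infty$ along a sequence, and $J=J(W)$ satisfies
$$10g\le J\le QW/\log2,\qquad q_J\to q_*,\qquad \mathrm H(J).$$
Constants in these sections may depend on $Q$ and $K$.

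There are at most $e^{32W}$ pairs of a square and a block in $\Lambda_{J+1}$. By a union bound and (2.4), there is an event $\mathcal G$ with $\mathbf P(\mathcal G)\to1$ on which the edges of $\Lambda_{J+1}$ are tame and
$$N_U(S)\le16K\quad\text{for all squares }U,S\subset\Lambda_J\text{ with }\operatorname{side}(S)\le2^J.$$
All domains $U$ below are squares in $\Lambda_{J-5}$.

We write $o_P(1)$ for quantities tending to zero in probability, uniformly in the deterministic points, squares and scales involved. We use two elementary principles.

- If $X_i=o_P(1)$, and the average of $X_i^4$ is bounded on an event of probability tending to one, then the average of $X_i^2$ is $o_P(1)$.
- A bounded stationary field whose value at $x$ depends only on the environment in $\Lambda_i(x)$ obeys the law of large numbers on squares of side $\gg2^i$.

**Lemma 3.1.** *For a square $S\subset\Lambda_{J-3}$,*
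$$\sup_b|\log(m_U(b)/m_U(S))|=o_P(1),$$
*where $b$ ranges over the squares in $S$ of side at least $\Gamma^{-9}\operatorname{side}(S)$. Also, $m_U(b)=1+o_P(1)$ simultaneously for all squares $b\subset U$ of side at least $\Gamma^{-8}\operatorname{side}(U)$.*

*Proof.* Enclose $S$ in a block of at most twice its side. Subdivide that block $11g$ times, stopping earlier if we reach sites. Apply Proposition 2.3, with $k=1$ and $t=W^{1/4}$, to each of the $O(W^{22})$ blocks that were subdivided. With probability tending to one, each subdivision changes $\log m$ by $O(W^{-3/8})$. The total change is $o(1)$.

Each admissible $b$ is a union of final blocks, apart from a fraction $O(1/\Gamma)$ of its sites. On $\mathcal G$ those sites carry a fraction $o(1)$ of $\sum_b\psi$. This proves the first claim. For the second, take $S=3U$ and recall that $\psi_U=1$ outside $U$. ∎

**Lemma 3.2.** *Let $V\subset U$ be squares, with $V$ of side $s$. Let $b\subset V$ be a square of side at most $\max(1,s/\Gamma^2)$, at distance at least $s/\Gamma$ from $V^c$. Then*
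$$\sup_b\Big|\frac{\psi_U}{m_U(V)\,\psi_V}-1\Big|=o_P(1).$$

*Proof.* Enlarge $b$ to have side $\lceil s/\Gamma^2\rceil$. The ratio $h=\psi_U/\psi_V$ is harmonic in $V$ for the conductances of $\psi_V$. Apply Lemma 2.2 to $h-\inf h$ and $\sup h-h$ on the squares $3^ib$, for $i\le c\log\Gamma$. On $\mathcal G$ the oscillation contracts by a fixed factor at each step, so $\operatorname{osc}_bh\le o(1)\inf_bh$. The $\psi_V$-weighted average of $h$ on $b$ is $m_U(b)/m_V(b)$. By Lemma 3.1 this is $m_U(V)(1+o_P(1))$. ∎

Define the stationary fields $M_j(x)=\psi_{\Lambda_j(x)}(x)$. Lemma 3.2 gives
$$\psi_U(x)=m_U(\Lambda_j(x))\,M_j(x)\,(1+o_P(1))\qquad\text{whenever }\Lambda_j(x)\subset U.\tag{3.1}$$

## 4 The martingale on the exponential scale

Write $M_j=M_j(0)$ and $A_j=G_{\Lambda_j}(0,0)$. We regard these as functions of $q_j\in[0,Q]$, interpolated linearly and held constant after $j=J-5$.

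**Proposition 4.1.** *Along a subsequence, $(M,A)$ converges in law, in the uniform topology, to $(Z,[Z])$. Here $Z$ is a positive continuous local martingale with $Z(0)=1$, and*
$$\mathbf E|\log(Z(q')/Z(q))|^4\le C(q'-q)^2.\tag{4.1}$$

We first bound a single step.

**Lemma 4.2.** *On $\mathcal G$ we have $\psi_U(0)\asymp m_U(\Lambda_j)M_j$ whenever $\Lambda_j\subset U$. Moreover, for $j<J-5$,*
$$M_{j+1}\asymp M_j,\qquad 0\le A_{j+1}-A_j\le CM_j^2/W,\qquad A_0\le C/W.$$

*Proof.* For bounded $j$, the values of each field on $\Lambda_{j+2}$ are comparable, and the resistance along a straight path bounds $A_j$ and $A_{j+1}$. So let $j$ be large.

By (2.4), the averages of $\psi_{\Lambda_j}$ on squares of side comparable to $2^j$ in $\Lambda_{j+1}$ are comparable to its exterior value $1$. Lemma 2.2, applied to $\psi_U/\psi_{\Lambda_j}$, now gives the first claim. Taking $U=\Lambda_{j+1}$ gives $M_{j+1}\asymp M_j$.

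Use the conductances of $\psi_{\Lambda_{j+1}}$, and let $f=\gamma_{\Lambda_{j+1}}(0,\cdot)$. Let $S$ be the circuit just outside $\Lambda_j$. By (2.2) and the maximum principle,
$$A_{j+1}-A_j\le M_{j+1}^2\max_Sf.$$
A bounded chain of Harnack inequalities gives $\max_Sf\le Cs$, where $s=\min_Sf$. The function $f\wedge s$ equals $s$ on $\Lambda_j$, vanishes outside $\Lambda_{j+1}$, and has energy at most $s$. Now (2.3) on $\Lambda_{j+2}$ gives $s^2\le Cs/W$. ∎

*Proof of Proposition 4.1.* Put $\xi_j=M_{j+1}/M_j-1$ and $a_j=(A_{j+1}-A_j)/M_j^2$. Apply Lemma 2.1 with $\theta=-s\delta_0/M_j$. For every real $s$, the conditional mean of $e^{s\xi_j-s^2a_j/2}$, given the weights and $\beta_{\Lambda_j}$, is at most one. By Lemma 4.2,
$$\mathbf E\big[e^{s(\xi_j+\dots+\xi_{j'-1})};\mathcal G\big]\le e^{Cs^2(j'-j)/W}.$$
In particular $\mathbf E[\xi_j^8;\mathcal G]\le CW^{-4}$. Since $|\log(1+\xi_j)-\xi_j|\le C\xi_j^2$ on $\mathcal G$, we obtain
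$$\mathbf E[|\log(M_{j'}/M_j)|^4;\mathcal G]\le C(q_{j'}-q_j)^2.$$
Also $M_0\to1$ by Lemma 3.1. Thus $\log M$ is tight, and so is $A$ by Lemma 4.2.

Let $(Z,\mathcal A)$ be a limit. It satisfies (4.1). For $\lambda\ge0$, the process $e^{-\lambda M_j-\lambda^2A_j/2}$ is a bounded martingale by Lemma 2.1, so $e^{-\lambda Z-\lambda^2\mathcal A/2}$ is a martingale. In particular $Z$ is a semimartingale. By Itô's formula, its finite-variation part equals $\frac\lambda2([Z]-\mathcal A)$ for every $\lambda>0$. So that part vanishes and $[Z]=\mathcal A$. ∎

We fix such a subsequence and put $\bar u(q)=\mathbf E\log Z(q)$. This function is continuous by (4.1).

## 5 The effective conductance

The goal of this section is to identify the limit.

**Proposition 5.1.** *For $q\le q_*$, we have $[Z](q)=\frac1{2\pi}\int_0^qZ^2e^{-2\bar u}$. Thus $Z$ solves (1.2) on $[0,q_*]$.*

We bound resistances from below with test functions, and from above with flows, which are gradients on the dual lattice. A sign $\sigma=\pm1$ lets us treat both at once.

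### 5.1 Cell problems

For an edge $e=xy$, let $e^\sigma$ be $e$ if $\sigma=1$ and its dual edge if $\sigma=-1$. Let $\hat e$ be the unit vector along $e^\sigma$, and $\nabla_e$ the corresponding increment. Put $\kappa_e=(c_e/W)^\sigma$. For a set $b$, let $\omega_b(e)$ be half the number of endpoints of $e$ in $b$. For a block $b$, define a symmetric matrix by
$$p\cdot a(b;\psi)p=\min_\chi\frac1{|b|}\sum_e\omega_b(e)\kappa_e(p\cdot\hat e+\nabla_e\chi)^2,\qquad p\in\mathbf R^2.$$
Here $\chi$ is supported on the primal or dual vertices all of whose edges have $\omega_b=1$. On $\mathcal G$ we have $|a(b;\psi)|\le Cm(b)^{2\sigma}$.

Minimizers on disjoint blocks can be added without interacting. Let $\vartheta$ be a function on edges, choose a vector $p_b$ for each block, and let $\chi$ be the sum of the corresponding minimizers. On $\mathcal G$, for each block,
$$\Big(\frac1{|b|}\sum_e\omega_b\kappa_e(\vartheta_e+\nabla_e\chi)^2\Big)^{1/2}\le(p_b\cdot a(b;\psi)p_b)^{1/2}+Cm(b)^\sigma\max_{\omega_b(e)>0}|\vartheta_e-p_b\cdot\hat e|.\tag{5.1}$$

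For $b$ of side $2^j$, let $b^+$ be the square of sites within distance $2\Gamma^22^j$ of $b$. Let $\tilde a(b)$ be $a(b;\psi_{b^+})$, replaced by zero if its norm exceeds a large constant. By Lemma 3.1 this replacement has probability $o(1)$. Lattice symmetry gives $\mathbf E\tilde a(b)=\alpha_jI$ for a scalar $\alpha_j$. Lemma 3.1 and $W_e/W\to1$ give $\alpha_0\to1$.

**Lemma 5.2.** *If $b$ has side $2^{j+3g}$ and $3b\subset U$, then $a(b;\psi_U)\le m_U(b)^{2\sigma}(\alpha_j+o_P(1))I$.*

*Proof.* Tile $b$ by blocks $b_i$ of side $2^j$. Adding minimizers shows that $a(b;\psi_U)$ is at most the average of the $a(b_i;\psi_U)$. By Lemmas 3.1 and 3.2,
$$m_U(b)^{-2\sigma}a(b_i;\psi_U)=\tilde a(b_i)+o_P(1).$$
With probability tending to one, these matrices are all bounded. The $\tilde a(b_i)$ have dependence range $O(\Gamma^2)$ in a $\Gamma^3\times\Gamma^3$ array, so their average is $\alpha_jI+o_P(1)$. ∎

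**Lemma 5.3.** *Suppose that $q_j\to q$ and $q_{j'}\to q'$, with $0\le q<q'<q_*$. Put $\mu=\sigma(\bar u(q')-\bar u(q))$. Then*
$$\alpha_{j'}\le\alpha_j\big(e^{2\mu}+C(q'-q)^{3/2}\big)+o(1).$$

*Proof.* Let $B$ be a block of side $2^{j'}$ and $\psi=\psi_{B^+}$. We work on $\mathcal G\cap\{1/2\le m(B)\le2\}$. Tile $B$ by blocks of side $2^{j+5g}$, and let $v$ equal $\sigma\log m$ on each. Rescale $B$ to the unit torus. By Jensen's inequality and (2.4), $\int e^{8|v|}\le C$.

*Step 1: the law of $v$.* By (3.1), used at the scales $j$ and $j'-g$, and by Lemma 3.1,
$$v(x)=\sigma\log\big(M_{j'-g}(x)/M_j(x)\big)+o_P(1).$$
The field on the right is stationary and has dependence range $o(2^{j'})$. Its one-point law converges to that of $\sigma\log(Z(q')/Z(q))$. Apply the law of large numbers to its truncations, and remove the truncation with the exponential bound on $v$. We find that the average of $v$ on each fixed dyadic subsquare of the torus is $\mu+o_P(1)$. In the same way, (4.1) gives
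$$\|v\|_4\le C(q'-q)^{1/2}+o_P(1).\tag{5.2}$$

*Step 2: a test function.* For $p\in\{e_1,e_2\}$, let $\phi_p$ be the periodic mean-zero solution of $\Delta\phi_p=-2\partial_pv$. The Calderón–Zygmund inequality gives $\|\nabla\phi_p\|_s\le C_s\|v\|_s$ for $1<s<\infty$. The map $v\mapsto\phi_p$ is compact on $L^s$ and annihilates constants. So Step 1 gives $\|\phi_p\|_s=o_P(1)$.

Let $\varrho$ be a smooth mollifier at lattice scale $2^{j+4g}$. Then $v*\varrho=v$ outside a set of measure $O(1/\Gamma)$, so $\|\nabla\phi_p*\varrho-\nabla\phi_p\|_s\to0$. Let $\zeta$ be a smooth cutoff, compactly supported in the open unit square and equal to one outside a boundary layer of width $\epsilon$. Set
$$F=p\cdot x+\zeta\,(\phi_p*\varrho).$$
Then $\nabla F=p+\zeta\nabla\phi_p+o_P(1)$ in every $L^s$.

Tile $B$ by cells $b$ of side $2^{j+3g}$. Apply (5.1) to the lattice increments of $F$, scaled back to $B$, with $p_b$ the value of $\nabla F$ at the centre of $b$. Let $\Phi$ be the average of $|\phi_p|+|\nabla\phi_p|$ over balls of twice the mollification radius. It is bounded in every $L^s$. On each cell,
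$$|p_b|\le C_\epsilon(1+\Phi),\qquad|\nabla F-p_b|\le C_\epsilon\Phi/\Gamma.$$
The last term of (5.1) is therefore negligible in mean square.

Let $r_b$ be the norm of the positive part of $a(b;\psi)-\alpha_je^{2v}I$. Lemmas 3.1 and 5.2 give $r_b=o_P(1)$, and the average of $r_b^4$ is bounded. By Hölder's inequality,
$$p\cdot a(B;\psi)p\le\alpha_j\int e^{2v}|p+\nabla\phi_p|^2+C\epsilon^{1/2}+o_P(1).$$
We let $\epsilon\to0$ after $W\to\infty$.

*Step 3: the trace.* Write $\bar v=\int v$. We have $\int|\nabla\phi_p|^2=-2\int v\,\partial_p\phi_p$ and $\sum_p\partial_p\phi_p=-2(v-\bar v)$. Taylor expansion gives
$$\frac12\sum_p\int e^{2v}|p+\nabla\phi_p|^2=1+2\bar v+2\int v^2+\sum_p\int v\,\partial_p\phi_p+R=1+2\bar v+2\bar v^2+R,$$
where
$$|R|\le C\sum_p\int e^{2|v|}(|v|+|\nabla\phi_p|)^3\le C\|v\|_4^3.$$
The cancellation of $\int v^2$ is special to dimension two. Now use (5.2) and $\bar v=\mu+o_P(1)$, and take the expectation of the bounded variable $\frac12\operatorname{tr}\tilde a(B)$. ∎

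Apply Lemma 5.3 on $n$ equal windows covering $[0,q]$. The accumulated relative error is $O(n^{-1/2})$, and we let $n\to\infty$ after $W\to\infty$. This gives $\alpha_j\le e^{2\sigma\bar u(q)}+o(1)$ whenever $q_j\to q\in(0,q_*)$. By Lemma 5.2, for blocks $b$ of side $2^j$ with $3b\subset U$,
$$a(b;\psi_U)\le m_U(b)^{2\sigma}\big(e^{2\sigma\bar u(q_j)}+o_P(1)\big)I,\tag{5.3}$$
uniformly for $q_j$ in compact subsets of $(0,q_*)$.

### 5.2 The resistance from the origin

*Proof of Proposition 5.1.* Take $U=\Lambda_{J-5}$, $\psi=\psi_U$ and $m_i=m(\Lambda_i)$. By (2.2), $A_j=\psi(0)^2R_j$, where $R_j$ is the effective resistance from $0$ to $\Lambda_j^c$. By (3.1) and Lemma 4.2, the ratio $\psi(0)/(m_iM_i)$ is $1+o_P(1)$ and is bounded above and below on $\mathcal G$.

Let $\vartheta$ be the increments of $\log|x|$ along primal edges if $\sigma=1$, and of $\arg x$ along dual edges if $\sigma=-1$. Consider the shells
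$$S_i=[-2^{i+1},2^{i+1})^2\setminus[-2^i,2^i)^2,$$
and note that $\int_{S_i}|x|^{-2}\,\mathrm dx=2\pi\log2$. For $q_i$ in a compact subset of $(0,q_*)$, tile $S_i$ by blocks of side $2^{i-g}$. Then (5.1), (5.3) and Lemma 3.1 give a function $\chi_i$, supported inside $S_i$, with
$$\sum_e\omega_{S_i}(e)\kappa_e(\vartheta_e+\nabla_e\chi_i)^2\le m_i^{2\sigma}\big(2\pi\log2\;e^{2\sigma\bar u(q_i)}+o_P(1)\big).\tag{5.4}$$
On $\mathcal G$ the left side is at most $Cm_i^{2\sigma}$. This cruder bound also holds on the other shells, with $\chi_i=0$.

Take $\sigma=-1$. Then $(\vartheta+\sum_i\nabla\chi_i)/2\pi$ defines a unit flow from the origin. Thomson's principle gives, for $q_j\to q<q_*$,
$$A_j\le\frac1{2\pi}\sum_{i\le j}\frac{\log2}WM_i^2e^{-2\bar u(q_i)}+o_P(1).$$
Here the shells with $q_i<\epsilon$ cost at most $C\epsilon\max_iM_i^2$, and we let $\epsilon\to0$. Hence $[Z](q)\le\frac1{2\pi}\int_0^qZ^2e^{-2\bar u}$.

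Take $\sigma=1$, and let $q_j\to q$ and $q_{j'}\to q'$ with $0<q<q'<q_*$. By the series law, $R_{j'}-R_j$ is at least the resistance from $\Lambda_{j+1}$ to $\Lambda_{j'}^c$. Use as a test function $\log|x|$ truncated to $[(j+2)\log2,\,j'\log2]$, plus the $\chi_i$ for $j+3\le i\le j'-2$. Its total drop is $W(q'-q+o(1))$. By (5.4), its energy is at most
$$W^2\psi(0)^2\Big(2\pi\sum_{i=j}^{j'}\frac{\log2}WM_i^{-2}e^{2\bar u(q_i)}+o_P(1)\Big).$$
Therefore
$$[Z](q')-[Z](q)\ge\frac{(q'-q)^2}{2\pi\int_q^{q'}Z^{-2}e^{2\bar u}}.$$
Summing over a fine partition gives the matching lower bound, since $Z$ and $\bar u$ are continuous. Continuity also covers the endpoint $q_*$. ∎

The limit is unique, so Proposition 4.1 holds along the whole sequence. The constant in the next statement does not depend on $K$.

**Corollary 5.4.** *Let $K_0=2e^{64\tau(Q)}$. Then $\mathbf P(N_U(U)>K_0)\to0$, uniformly over squares $U\subset\Lambda_{J-5}$.*

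*Proof.* Let $U$ have side $s$. If $s\le\Gamma^8$, then $\psi_U\to1$ uniformly by Lemma 3.1. Otherwise choose $i$ with $2^i\asymp s/\Gamma$. Passing to a subsequence, assume that $q_i\to q\le Q$.

By (3.1) and Lemma 3.1, $\psi_U(x)=M_i(x)(1+o_P(1))$ for all but a fraction $o(1)$ of the sites of $U$. The law of large numbers applies to truncations of $M_i(x)^{\pm8}$, and (2.5) removes the truncation. So $N_U(U)$ converges in probability to $\mathbf EZ(q)^8\,\mathbf EZ(q)^{-8}=e^{64\tau(q)}$. ∎

## 6 Closing the induction

**Proposition 6.1.** *For every $Q<2\pi$ there is $K=K(Q)$ such that $\mathrm H(\lfloor QW/\log2\rfloor)$ holds for all large $W$.*

*Proof.* The constants $K_1,K_2,\dots$ below depend only on $Q$, and we choose $K$ at the end. Constants $C_K$ and deterministic terms $o(1)$ may depend on $K$.

Suppose that the claim fails along a sequence $W\to\infty$. Let $J\ge0$ be maximal such that $\mathrm H(J)$ holds, and pass to a subsequence along which $q_J$ converges. We prove $\mathrm H(J+1)$, which is a contradiction. Fix a square $U$ and a block $B$ of side $2^j$, where $j=J+1$. Put
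$$k_1=\min(j,\lfloor\log_2\log W\rfloor),\qquad k_2=\min(j,10g).$$

*Step 1: the exceptional event.* We claim that, with probability at least $1-e^{-50W}$,
$$N_U(b)\le K_1\quad\text{for all but a fraction }o(1)\text{ of the }b\in\mathcal B_{k_2}.\tag{6.1}$$
This is trivial if $k_2=j$. Otherwise call $b$ *typical* if the edges of $3b$ are tame and $N_{3b}(3b)\le K_0$. By Corollary 5.4 this has probability $1-o(1)$. It depends only on the environment in $3b$.

There are at least $W^{20}$ blocks, and they split into $16$ independent families. By Hoeffding's inequality, the atypical fraction is $o(1)$ outside an event of probability $e^{-W^2}$. If $b$ is typical and $3b\subset U$, then Lemma 2.2 applied to $\psi_U/\psi_{3b}$ gives $N_U(b)\le K_1$. Blocks disjoint from $U$ have $N_U=1$. The remaining blocks lie along the boundary of $U$ and form a fraction $o(1)$. This proves (6.1).

We also require that $B$ has tame edges, and that Proposition 2.3 holds with $t=41W$ for all $k\le k_2$. The total probability discarded is less than $e^{-40W}$. It suffices to show that, on the remaining event, $N(B)\le K$ if no smaller block in $B$ is bad.

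*Step 2: bounds that depend on $K$.* If $j\ge2$, cover $B$ by nine overlapping blocks of half its side. Then (2.4) gives $N(B)\le C_K\le W$. So (2.5) holds on $B$, and for $k\le k_2$, (2.6) gives
$$\sum_{b\sim b'\in\mathcal B_k}\delta_{bb'}^2\le C_K(4^kW^{-1}\log W+1).\tag{6.2}$$
Let $v_k$ equal $\log m(b)$ on each $b\in\mathcal B_k$. The value of $v_{k-1}$ on a block lies between the values of $v_k$ on its four children. Hence
$$\langle|v_{k_2}-v_{k_1}|\rangle_B\le C_K\sum_{k_1<k\le k_2}\big((W^{-1}\log W)^{1/2}+2^{-k}\big)=o(1).\tag{6.3}$$

*Step 3: most blocks obey a bound independent of $K$.* Call $b\in\mathcal B_{k_1}$ *regular* if $\langle(\psi/m(b))^{\pm8}\rangle_b\le K_2:=2e^8K_1$. Call a pair $b\sim b'$ regular if both blocks are regular and $\delta_{bb'}\le1$. If $k_1=j$, all blocks are regular, and we declare all pairs regular too.

Suppose that $k_1<j$. Consider the sites at which $|v_{k_2}-v_{k_1}|>1$, or whose block in $\mathcal B_{k_2}$ violates (6.1). By (6.1) and (6.3), they fill a fraction $o(1)$ of $b$, for all but a fraction $o(1)$ of the $b\in\mathcal B_{k_1}$. By (2.5), they carry a fraction $o(1)$ of $\sum_b\psi^{\pm8}$ for such $b$. The other sites contribute at most $e^8K_1$ to $\langle(\psi/m(b))^{\pm8}\rangle_b$. So all but a fraction $o(1)$ of the blocks are regular. By (6.2), the same is true of the pairs.

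In either case, (2.6) and $4^{k_1}\log W\le W$ give
$$\sum_{\text{regular pairs}}\delta_{bb'}^2\le K_3.\tag{6.4}$$

*Step 4: exponential integrability.* Identify $\mathcal B_{k_1}$ with an $n\times n$ grid, whose edges are the pairs. Let $\bar v$ be the mean of $v_{k_1}$. Averaging over discretized straight segments gives the usual potential estimate (compare [GT01, §7.8])
$$|v_{k_1}(b)-\bar v|\le C\sum_e\frac{\delta_e}{1+\operatorname{dist}(b,e)}=:I(b)+I'(b),$$
where $I$ collects the regular pairs and $I'$ the others.

By Young's convolution inequality and (6.4), $\langle I^s\rangle^{1/s}\le C\sqrt{sK_3}$ for all $s\ge2$. Thus $\langle e^{8I}\rangle\le K_4$. By Cauchy–Schwarz, (6.2) and Step 3,
$$\langle I'\rangle\le Cn^{-1}\sum_{\text{irregular pairs}}\delta_e=o(1).$$

On a regular block with $I'(b)\le1$ we have $\langle(\psi e^{-\bar v})^{\pm8}\rangle_b\le e^8K_2e^{8I(b)}$. The other blocks, if there are any, fill a fraction $o(1)$ of $B$. By (2.5), they carry a fraction $o(1)$ of $\sum_B\psi^{\pm8}$. Consequently
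$$N(B)\le(1+o(1))(e^8K_2K_4)^2.$$
Choosing $K=2(e^8K_2K_4)^2$ completes the proof. ∎

## 7 Proofs of Theorems 1.1 and 1.2

*Proof of Theorem 1.1.* Let $q<Q<2\pi$. By Proposition 6.1, Sections 3–5 apply with $J=\lfloor QW/\log2\rfloor$. Put $j=\lfloor\log_2L\rfloor$ and $U=[-L,L]^2$. By (3.1) and Lemma 3.1, $\psi_L(0)=M_j(1+o_P(1))$. Also $A_j\le G_U(0,0)\le A_{j+1}$. Propositions 4.1 and 5.1 give
$$(\psi_L(0),G_U(0,0))\xrightarrow{\ \mathrm{law}\ }(Z(q),[Z](q)).\tag{7.1}$$

Now let $q\ge2\pi$. The martingale property shows that $\mathbf E\psi_L(0)^{1/2}$ is nonincreasing in $L$. For every $q'<2\pi$, it follows that
$$\limsup\mathbf E\psi_L(0)^{1/2}\le\mathbf EZ(q')^{1/2}=(1-q'/2\pi)^{1/8}.$$
Let $q'\uparrow2\pi$. ∎

*Proof of Theorem 1.2.* Given the environment, $V_L$ is geometric. By (2.2) and (1.1), its mean is
$$\sum_{y\sim0}c_{0y}\,\gamma_U(0,0)=2\beta_0G_U(0,0).$$
The Laplace transform of $\beta_0$ shows that $2\beta_0/(4W)\to1$ in probability.

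For $q<2\pi$, the variables $\psi_L(0)$ are uniformly integrable, since they and their limit are nonnegative with mean one. So (7.1) persists after weighting by $\psi_L(0)$. In the time variable $t=\tau(\cdot)$, weighting by $Z(q)$ turns $\log Z$ into $B(t)+t/2$. Hence $[Z](q)$ becomes $\int_0^{\tau(q)}e^{2B(t)+t}\,\mathrm dt$, which proves the first claim.

This integral diverges as $q\uparrow2\pi$. Since $V_L$ is nondecreasing in $L$, the second claim follows. ∎

## 8 Multipoint statistics

*Proof of Theorem 1.3.* By (3.1) and Lemma 3.1, we may replace $\psi_L(x_i)$ by $M_j(x_i)$ with $j=\lfloor\log_2L\rfloor-1$. We prove the resulting statement for any sequence with $q_j\to q\ge r:=\max q_{ik}$, by induction on $n$. The case $n=1$ follows from Propositions 4.1 and 5.1.

If $r>0$, the relation $q_{ik}<r$ is an equivalence relation with at least two classes. Choose $j_1$ with $q_{j_1}\to r$ so that the boxes $\Lambda_{j_1}(x_i)$ of different classes are at distance at least two. By independence and the induction hypothesis, $\Xi=(\log M_{j_1}(x_i))_i$ converges to a Gaussian vector with means $-\tau(r)/2$ and covariances $\tau(r)-\tau(q_{ik})$. If $r=0$, the same holds with $j_1=0$. If $r=q$, tightness of $\log M$ finishes the proof.

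Otherwise choose $j_2$ with $q_{j_2}\to r$ so that $\Lambda_{j_2}(x_1)$ contains every $\Lambda_{j_1}(x_i)$. By tightness, $M_{j_2}(x_i)/M_{j_1}(x_i)\to1$ in probability. Apply (3.1) in $U=\Lambda_{j+1}(x_1)$, at the scales $j$ and $j_2$. With Lemma 3.1 this gives
$$\frac{M_j(x_i)}{M_{j_2}(x_i)}=\frac{M_j(x_1)}{M_{j_2}(x_1)}\,(1+o_P(1))\qquad\text{for all }i.$$

The vector $\Xi$ is determined by the environment in $\Lambda_{j_2}(x_1)$. So the limit $Z$ at $x_1$ remains a local martingale after time $r$ when its filtration is enlarged by the limit of $\Xi$. The bracket of $\log Z$ is deterministic. Hence $\log(Z(q)/Z(r))$ is independent of the limit of $\Xi$, and is Gaussian with variance $\tau(q)-\tau(r)$ and mean $-(\tau(q)-\tau(r))/2$. Adding it to each coordinate gives the stated law. ∎
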